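\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\setlist{noitemsep}
\def\hl{\text{\sc HL}}
\newcommand{\tow}{\operatorname{tow}}

\begin{document}
\title{On the Approximability of Hub Labeling\\ with Unique Shortest Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A hub labeling (\hl) gives every vertex a set of hubs so that any two vertices share a hub on a shortest path between them. Finding the smallest \hl\ is NP-hard even when shortest paths are unique, and the best known approximation ratio for this case is logarithmic. We show that the right ratio is $2^{\Theta(\log^* n)}$. We give a deterministic $2^{O(\log^* n)}$-approximation algorithm and prove that a ratio of $2^{c\log^* n}$ is NP-hard to achieve for some constant $c>0$. Both bounds hold for the total size and for the maximum label size.
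\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected undirected graph with $n$ vertices and positive edge lengths. A \emph{hub labeling}~\cite{CHKZ} assigns to each vertex $u$ a \emph{label} $L(u)\subseteq V$, whose elements are the \emph{hubs} of $u$. It must have the \emph{cover property}: for all $u,v\in V$, some vertex of $L(u)\cap L(v)$ lies on a shortest $u$--$v$ path. If distances to hubs are stored, two labels suffice to answer a distance query. The space used is proportional to the \emph{total size} $\sum_u|L(u)|$, and the worst-case query time to the \emph{maximum size} $\max_u|L(u)|$. We write $D$ for the largest number of vertices on a shortest path.

Both objectives can be approximated within $O(\log n)$~\cite{CHKZ,BGGN}. Babenko et al.~\cite{BGKSW} proved that minimizing the total size is NP-hard, even when shortest paths are unique. White~\cite{White} proved NP-hardness for the maximum size. Angelidakis, Makarychev and Oparin~\cite{AMO} strengthened these results to $\Omega(\log n)$ hardness of approximation, using graphs with many ties between shortest paths.

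Ties disappear under any generic perturbation of the lengths, and much of the literature assumes that there are none. For this case~\cite{AMO} gives an $O(\log D)$-approximation of the total size. To our knowledge, this ratio, the $O(\log n)$ ratio for the maximum size, and NP-hardness of the exact problem are the best published bounds.

We prove the following for graphs with unique shortest paths.
\begin{itemize}
\item A deterministic polynomial-time algorithm approximates (Theorem~\ref{thm:upper})
 \begin{itemize}
 \item the total size within $2^{O(\log^* D)}$, and so within $2^{O(\log^* n)}$,
 \item the maximum size within $2^{O(\log^* n)}$.
 \end{itemize}
\item For some $c>0$, it is NP-hard to approximate either objective (Theorem~\ref{thm:lower})
 \begin{itemize}
 \item within $2^{c\log^* n}$,
 \item within $2^{c\log^* D_0}$ on graphs with $D\le D_0$, for every large constant $D_0$.
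 \end{itemize}
\end{itemize}
Thus the NP-hardness theorem of~\cite{BGKSW} becomes an approximation threshold that is tight up to the constant in the exponent. The threshold is below every fixed iterate of the logarithm, but exponentially above the $\Theta(\log^* n)$ threshold of asymmetric $k$-center~\cite{Chuzhoy}.

We use several known ideas. The linear program and the first step of its rounding come from~\cite{AMO}. Replacing two numbers by the position of a bit in which they differ goes back to the stepping-up lemma~\cite{EHR} and to Cole and Vishkin~\cite{CV}. Passing between a line and the levels of a tree is the basis of the upper and lower bounds for the private interior point problem~\cite{BNSV,KLMNS}. Our first reduction uses biased long codes, as in the hardness of hypergraph vertex cover~\cite{DGKR}.

\section{Preliminaries}

Logarithms are binary, $[m]=\{1,\dots,m\}$, and $\tow(h)$ is a tower of $h$ twos. The unique shortest $u$--$v$ path is $P_{uv}$.

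\subsection{Linear Relaxation}

A \emph{fractional labeling}~\cite{AMO} is a nonnegative vector $x$ with
\[
\sum_{w\in P_{uv}}\min(x_{uw},x_{vw})\ge1\qquad\text{for all }u,v\in V .
\]
Let $X_u=\sum_w x_{uw}$. Every labeling gives a fractional one with $X_u=|L(u)|$, and linear programming minimizes $\sum_uX_u$ or $\max_uX_u$ in polynomial time.

\subsection{Label Cover and Sunflowers}

A \emph{Label Cover} instance is a bipartite multigraph with an alphabet $\Sigma$ and a map $\pi_e:\Sigma\to\Sigma$ for each edge $e$. An assignment of symbols to vertices satisfies $e$ if $\pi_e$ sends the symbol of its left end to the symbol of its right end.

\begin{theorem}[Moshkovitz and Raz~\cite{MR}; see also~\cite{Mos}]\label{thm:mr}
Let $\varepsilon\ge1/\log n_0$. A 3SAT formula of size $n_0$ can be mapped, in time polynomial in $n_0$ and $|\Sigma|$, to a biregular Label Cover instance with degrees $\mathrm{poly}(1/\varepsilon)$ and $|\Sigma|\le\exp(\mathrm{poly}(1/\varepsilon))$. If the formula is satisfiable, so is the instance. Otherwise no assignment satisfies more than an $\varepsilon$ fraction of the edges.
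\end{theorem}

A \emph{sunflower} is a family of sets any two of which have the same intersection, called the \emph{core}.

\begin{lemma}[Erd\H{o}s and Rado~\cite{ER}]\label{lm:sun}
Any family of more than $b!K^b$ sets of size $b$ contains a sunflower with $K+1$ members.
\end{lemma}

\section{Upper Bounds}

In this section we round a fractional labeling $x$. The idea is that $u$ and $v$ thin out a stretch of $P_{uv}$ in the same way, and each round of thinning shrinks the range of certain keys logarithmically. After $O(\log^* n)$ rounds they find a common local maximum, which is their hub. The main task is to let $u$ do this for all $v$ at once with few hubs.

Fix $N\ge D$ and give each vertex a \emph{key} in $[N^2]$; we choose these at the end. Take $R=\Theta(\log^*N)$, $R\ge2$, so that $R-1$ iterations of $t\mapsto\lfloor\log t\rfloor+1$ bring $N^2$ down to at most $2$. Let $s=2^{CR}$ for a large constant $C$.

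\subsection{Segments and Cells}

Process the shortest-path tree of $u$ bottom-up, with weight $x_{uw}$ on vertex $w$. \emph{Mark} a vertex if the weight remaining in its subtree is at least $1/s$, and then erase that weight. There are at most $sX_u$ marks, $u$ is marked, and every vertical path of original weight at least $1/s$ contains a mark.

Let $T_u$ be the union of the paths from $u$ to its marks. Deleting the edges from marked and branching vertices to their children splits $T_u$ into $k_u\le2sX_u$ vertical paths, called \emph{segments}. The segments form a rooted tree. We count every node of a tree among its own descendants. The \emph{basic hubs} of $u$ are
\begin{enumerate}
\item its marks,
\item the vertices of segments with at least $N$ descendants,
\item the vertices of $T_u$ that have the same key as a proper ancestor or proper descendant in $T_u$.
\end{enumerate}
Hubs of the second kind lie on at most $k_u/N$ root paths, so there are at most $k_u$ of them. Let $Y_u$ be the number of hubs of the third kind.

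\begin{lemma}\label{lm:cells}
Suppose $u$ and $v$ have no common basic hub on $P_{uv}$. Then $P_{uv}$ has a subpath in $T_u\cap T_v$ with distinct keys that is divided into at least $s/2-4$ consecutive subpaths, called cells. Every segment of $u$ or $v$ that meets a cell lies in $P_{uv}$, meets at most two cells, and has fewer than $N$ descendants. If it meets an inner cell of a run of cells, it lies inside the run.
\end{lemma}
\begin{proof}
Give $w\in P_{uv}$ weight $\min(x_{uw},x_{vw})$. There is no common mark, so all weights are below $1/s$. Hence we can cut $P_{uv}$ into at least $s/2$ parts of weight at least $1/s$. Each part contains a mark of $u$ and a mark of $v$.

The path from $u$ to its mark in the last part is a union of segments of $u$. None of them meets three parts, since only the last vertex of a segment can be marked. If one that meets the third or a later part had $N$ descendants, the mark of $v$ in the first part would be a basic hub of $u$. The same holds for $v$. Remove two parts at each end and let the rest be the cells. Two vertices in the cells with equal keys would be common basic hubs.
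\end{proof}

\subsection{Words and Pieces}

Fix $u$. A \emph{word} is a set of vertices, called \emph{letters}, on one root path of $T_u$, each with a positive integer key. The \emph{top} of a word in a segment or cell is a letter there with the largest key.

To \emph{derive} a word at a segment $g$ in direction $d$ (up or down), scan its letters in direction $d$, beginning with all those in $g$. Keep a letter if its key exceeds all keys scanned before. If the kept keys are $\ell_1<\ell_2<\cdots$ and $\ell_0=0$, the new key of the $t$-th kept letter is the position of the highest bit in which $\ell_{t-1}$ and $\ell_t$ differ. This bit changes from $0$ to $1$, and cannot change back unless a higher bit changes. So in a derived word any two equal keys are separated by a larger one.

By convention $T_u$ is also a word. It can be derived only upwards, and deriving it at $g$ gives the root path that ends with $g$, with the original keys. After $R$ derivations from $T_u$ all keys are at most $2$, so at most three letters remain.

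The segments \emph{of} a word $\Lambda$ are those that contain its letters, and $|\Lambda|$ is their number. They form a forest $F(\Lambda,d)$ in which the parent of $g$ is the next segment in direction $d$ with a larger top. For $\Lambda=T_u$ we use the tree of segments. The word derived from $\Lambda$ at $g$ occupies exactly the path from $g$ to its root in this forest. Its letters and keys in a segment $g'\ne g$ depend only on $g'$ and its predecessor on that path.

The \emph{rank} of a node with $t$ descendants is $\lfloor\log t\rfloor$. A node has at most one child of its own rank, so the forest splits into maximal paths of constant rank. We use them to define \emph{pieces} of levels $0,\dots,R$. The only piece of level $0$ is $T_u$. Let $\Lambda$ be a piece and let $g_0,\dots,g_t$, $t\ge1$, be a maximal path of rank $r$ in $F(\Lambda,d)$, listed from child to parent. Derive $\Lambda$ at $g_0$ and keep the part in $g_1,\dots,g_t$. This is a piece of the next level, and it has at most $2^r$ segments. The pieces of level $j$ have at most $2^jk_u$ segments in total.

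We group the ranks into \emph{bands} $[r_\beta,r_{\beta+1})$, where
\[
r_0=0,\qquad r_{\beta+1}=r_\beta+\Delta_\beta,\qquad \Delta_\beta=2^{\lfloor r_\beta/(2R+1)\rfloor}.
\]
The last band is the one containing $\lfloor\log N\rfloor$. There are $O(R)$ bands. Indeed, at most $1+(2R+1)2^{-a}$ bands have width $2^a$, which gives $O(R)$ bands with $a\le4R$. For $a>4R$ the exponent of the next width is at least $2^{a/2}$, so only $O(\log^*N)$ bands follow.

\subsection{The Labels}

A \emph{state} consists of
\begin{itemize}
\item a piece $\Lambda$ of some level $j$, and a band $\beta$,
\item words $W_j,\dots,W_i$ with $j\le i\le R$, each derived from the preceding one,
\item a run $B$ of consecutive segments of $\Lambda$ such that $W_j$ agrees with $\Lambda$ on the \emph{span} of $B$, the shortest subpath of $T_u$ containing $B$.
\end{itemize}
At level $0$, $B$ contains all segments and its span is $T_u$. A state is \emph{fresh} if $i=j$, $W_j=\Lambda$, and $B$ contains all segments of $\Lambda$.

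If $j<i$, the \emph{route} is the sequence of segments of $B$ that contain letters of $W_{j+1}$, in the direction $d$ of that derivation. After scanning a route segment, the running maximum is the top of that segment. So the route is a path in $F(\Lambda,d)$, and ranks do not decrease along it. The first route segment of rank $r$ is the \emph{pivot} of rank $r$. The other route segments of rank $r$, if any, form a run $B_r$ in a piece $\Lambda_r$ of level $j+1$. They have the same predecessors on the route as in the definition of $\Lambda_r$, so $W_{j+1}$ agrees with $\Lambda_r$ on the span of $B_r$.

The first move below applies to fresh states, and the others to states with $j<i$.
\begin{description}
\item[Start.] Choose $d$ and a segment that is lowest in $F(\Lambda,d)$ among those of rank at least $r_\beta$. Derive $W_{i+1}$ from $W_i$ there.
\item[Advance.] Choose $d$ and a pivot with rank in band $\beta$. Derive $W_{i+1}$ from $W_i$ there.
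\item[Descend.] Choose $r$ in band $\beta$ with $B_r\neq\emptyset$. Replace $(\Lambda,B,j)$ by $(\Lambda_r,B_r,j+1)$. If now $j=i$, pass to the fresh state with piece $\Lambda_r$ and band $\beta$.
\item[Lower.] Decrease $\beta$ by one.
\end{description}

The label $L(u)$ contains the basic hubs and the top of every piece in each of its segments. In addition, for every state with $j<i$ that is reachable from a fresh state, it contains the top of $W_i$, if any, in each pivot with rank in band $\beta$.

\begin{lemma}\label{lm:size}
The label $L(u)$ can be computed in polynomial time, and $|L(u)|\le2^{O(R)}X_u+Y_u$.
\end{lemma}
\begin{proof}
Describe a state by the moves made since the last fresh state, and let $\beta$ be the band of that fresh state. The lowest segments of rank at least $r_\beta$ in a forest have disjoint sets of at least $2^{r_\beta}$ descendants. Over all pieces, this leaves at most $2^{R+2}k_u/2^{r_\beta}$ choices for Start.

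At most $O(R)$ moves follow, and their types and directions can be chosen in $2^{O(R)}$ ways. At most $2R$ of them choose a rank, and one more rank identifies the hub. Band widths do not grow under Lower, so these ranks can be chosen in at most $\Delta_\beta^{2R+1}\le2^{r_\beta}$ ways. Summing over $\beta$ gives $2^{O(R)}k_u=2^{O(R)}X_u$ descriptions, and we can enumerate them.
\end{proof}

\begin{lemma}\label{lm:cover}
The labels have the cover property.
\end{lemma}
\begin{proof}
We may assume that Lemma~\ref{lm:cells} applies to $u$ and $v$. We maintain a shrinking run $I$ of cells and a state for each of $u$ and $v$ such that
\begin{enumerate}[label=(\alph*)]
\item $I$ lies in the span of $B$, and $W_i$ has a letter in every cell of $I$;
\item the route segments that meet $I$ have ranks in bands at most $\beta$. For a fresh state we require this of all segments of $\Lambda$ that meet $I$, in each forest of $\Lambda$.
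\end{enumerate}
Initially $I$ contains all cells, and the states are fresh, of level $0$, with the last band. Round $i$ produces $W_{i+1}$ in both states. Afterwards neither state is fresh, and the two words $W_{i+1}$ agree on $I$.

\emph{Finding a hub.} Consider the beginning of a round $i\ge1$. Tops of adjacent cells have distinct keys. Suppose the top $z$ of an inner cell of $I$ is larger than the tops of both neighbors. Then $z$ is the unique top of $W_i$ in its segment $g$ of $T_u$, and $g$ is on the route. By (b), Lower moves take us to the band of the rank of $g$. If $g$ is a pivot, then $z\in L(u)$. Otherwise Descend to the run $B_r$ containing $g$. All ranks in the forests of $\Lambda_r$ are at most $r$, so we can repeat the argument. If we reach a fresh state, $z$ is the top of a piece in $g$. Thus $z\in L(u)$, likewise $z\in L(v)$, and we are done.

If there is no such $z$, the tops of the cells first decrease and then increase. Shrink $I$ to the longer monotone part, and let $d$ be the direction along $P_{uv}$ in which its tops increase. In round $0$ we skip this step, and each of $u,v$ takes $d$ to be the direction towards itself. Below, cells are numbered in direction $d$.

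\emph{Producing the next word.} We apply the following steps to $u$, and then to $v$.
\begin{enumerate}
\item If the state is fresh, take a segment of $\Lambda$ that meets the second cell, use its path to the root of $F(\Lambda,d)$ as the route, and drop the first three cells. In all cases the route now meets every cell of $I$.
\item Consider the half of $I$ that comes later along the route. If all route segments meeting it have ranks in band $\beta$, shrink $I$ to this half. Otherwise all route segments meeting the other half have ranks in lower bands. Then shrink $I$ to the other half, decrease $\beta$, and repeat this step.
\item If the state is fresh, let $g$ be a route segment meeting the second cell. Start at a lowest descendant of $g$ of rank at least $r_\beta$. Beyond $g$, the result is the word derived at $g$, and the route is unchanged.
\item If the state was not fresh and some pivot $g$ lies inside the first half of $I$, Advance at $g$.
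\item In the remaining case, no route segment meeting an inner cell of the first half is a pivot. So all these segments belong to one run $B_r$. Shrink $I$ to the first half without two cells at each end, Descend to $B_r$, and return to step 1.
\end{enumerate}
Descend preserves (a) and (b), and does not change $W_i$ on $I$. After step 3 or 4, drop all cells up to the last one meeting $g$, and one more. If $i\ge1$, the scan enters each remaining cell with the top of the preceding cell as its running maximum. Hence $W_{i+1}$ contains the top of each remaining cell, and on these cells it does not depend on $g$. So it is the same for $u$ and $v$. If $i=0$, both new words consist of all vertices of $I$ with their original keys. The invariants therefore hold after the round.

Rounds $0,\dots,R-1$ contain at most $2R$ Descend moves and $O(R)$ decreases of a band. So $I$ is shrunk $O(R)$ times, each time from $t$ cells to at least $t/2-O(1)$. If $C$ is large, $I$ always has at least $100$ cells. But $W_R$ has at most three letters. Hence some round finds a common hub.
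\end{proof}

\begin{theorem}\label{thm:upper}
On graphs with unique shortest paths, the total size of an \hl\ can be approximated within $2^{O(\log^*D)}$, and the maximum size within $2^{O(\log^*n)}$, in deterministic polynomial time.
\end{theorem}
\begin{proof}
We apply Lemmas~\ref{lm:size} and~\ref{lm:cover}. With $N=n$ and distinct keys, $Y_u=0$ and $|L(u)|\le2^{O(\log^*n)}X_u$ for every $u$. For the total size take $N=D$, and draw the keys from a universal hash family of polynomial size. The tree $T_u$ has at most $k_uD^2$ ancestor--descendant pairs, and each collides with probability at most $D^{-2}$. So the expectation of $Y_u$ is at most $2k_u$. We try all members of the family.
\end{proof}

\section{Lower Bounds}

In this section we show that the exponential dependence on $\log^*n$ is necessary. We first obtain a gap of $\Omega(T)$ for an auxiliary problem on $T$ lines. We then halve the number of lines repeatedly, paying a constant number of exponentiations in size each time. Finally we turn the one remaining line into a graph.

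Let $k$ be a large odd integer and $q=2^k$. A \emph{list instance} has $T$ \emph{lines}, each an ordered set of $m$ points, and \emph{left} and \emph{right players}. Each side has a positive integer \emph{budget}. A \emph{demand} $(u,v,Q)$ consists of a left player, a right player and a \emph{range} $Q$, which is a union of one nonempty interval from each line.

A \emph{solution} discards some players and gives a list $L(\cdot)$ of points to each of the others, so that $L(u)\cap L(v)\cap Q\ne\emptyset$ for every demand between kept players. A discarded player costs $q$, and a kept player costs the size of its list divided by its budget. The \emph{value} of the instance is the minimum, over solutions, of the average left cost plus the average right cost. In an optimal solution no list exceeds $q$ times its budget. The instance is \emph{feasible} if some solution keeps all players and has all lists within budget.

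\subsection{Many Lines}

A set of functions $h:\Sigma\to[q]$ \emph{covers} a symbol $\sigma$ if one of them has $h(\sigma)=1$.

\begin{lemma}\label{lm:entropy}
If each of $H_1,\dots,H_{2q}$ contains at least half of $[q]^\Sigma$, there are $h_i\in H_i$ that cover all but at most $12q^2$ symbols.
\end{lemma}
\begin{proof}
Generate uniform $h_i\in H_i$ in parallel, one coordinate at a time. Let $p_{i\sigma}$ be the probability that $h_i(\sigma)=1$ given the earlier coordinates of $h_i$. If $p_{i\sigma}\ge1/(2q)$ for all $i$, couple the draws so that one of them equals $1$. If $p_{i\sigma}<1/(2q)$, the conditional law of $h_i(\sigma)$ has relative entropy at least $\frac q2(\frac1q-p_{i\sigma})^2\ge\frac1{8q}$ nats with respect to the uniform law. For each $i$ the expected relative entropies sum to at most $\ln2$, by the chain rule. So the expected number of uncovered symbols is at most $2q\cdot8q\ln2<12q^2$.
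\end{proof}

Apply Theorem~\ref{thm:mr} with $\varepsilon=1/(300q^4)$, and let $S=4q\cdot q^{|\Sigma|}$. Replicate all edges equally until every degree is at least $10(S+1)$, and let $\mu$ be the largest degree. We build a list instance with $T=8q$ in which both budgets are $\kappa=2\mu S/q\ge T$.

There are $4q$ left lines and $4q$ right lines. Each has a point $(a,h)$ for every $a\in[\mu]$ and $h\in[q]^\Sigma$, and $q\kappa+1$ dummy points. The $S$ points $(a,\cdot)$ on the left lines form \emph{left slot} $a$, and right slots are defined likewise. A \emph{selection} is a subset of a slot with at most one point on each line. It covers the symbols that its functions cover.

A player is a pair $(w,\psi)$, where $w$ is a Label Cover vertex and $\psi$ maps the edges at $w$ to $[\mu]$. It is on the side of $w$. Consider an edge $e=(w,w')$ and players $(w,\psi)$, $(w',\psi')$. Let $X$ be a selection in left slot $\psi'(e)$ and $Y$ a selection in right slot $\psi(e)$ such that, for every $\sigma$, either $X$ covers $\sigma$ or $Y$ covers $\pi_e(\sigma)$. For every such choice and every $t\in[q\kappa+1]$ we add a demand between the two players. Its range is $X\cup Y$ together with the $t$-th dummy point of each remaining line.

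\begin{lemma}\label{lm:base}
If the formula is satisfiable, this instance is feasible. Otherwise its value is at least $q/160$.
\end{lemma}
\begin{proof}
The \emph{code} of $\sigma$ in a slot consists of the $S/q$ points with $h(\sigma)=1$. Given a satisfying assignment, $(w,\psi)$ lists the code of the symbol of $w$ in every slot of its own side. For each edge $e$ at $w$, it also lists the code of the symbol at the other end in slot $\psi(e)$ of the other side. This meets all demands within budget.

Now suppose a solution costs less than $q/160$. Call a slot on a player's own side \emph{light} if the player is kept and lists at most $S/4$ of its points. For a player of cost $y$, at most an $8y/q$ fraction of these slots are not light. On each side this averages to at most $1/20$. So for at least $9/10$ of the pairs $(w,a)$ on each side, slot $a$ is light for at least half of the maps $\psi$.

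For such a pair, let $C(w,a)$ be the most frequent light content of the slot. It occurs for at least a $2^{-S-1}$ fraction of the maps $\psi$. Let $n_e$ be the number of values that none of these maps takes at $e$. Then $\prod_e(1-n_e/\mu)\ge2^{-S-1}$, so $\sum_e n_e/\mu\le S+1$, and the average of $n_e/\mu$ over the edges at $w$ is at most $1/10$. Moreover, $C(w,a)$ occupies at most half of the slot on at least $2q$ lines. By Lemma~\ref{lm:entropy}, some selection disjoint from $C(w,a)$ leaves uncovered a set $U(w,a)$ of at most $12q^2$ symbols.

Choose an edge $e=(w,w')$ and $a,b\in[\mu]$ uniformly. With probability at least $3/5$ there are a kept player $(w,\psi)$ with $\psi(e)=b$ and content $C(w,a)$ in left slot $a$, and a kept player $(w',\psi')$ with $\psi'(e)=a$ and content $C(w',b)$ in right slot $b$. Then $\pi_e(U(w,a))$ meets $U(w',b)$. Otherwise the two selections, with a dummy index unused by $(w,\psi)$, would form an unmet demand.

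Fix the best $a,b$, and assign random symbols from the sets $U(w,a)$ and $U(w',b)$. In expectation this satisfies at least a $\frac35(12q^2)^{-2}>\varepsilon$ fraction of the edges. So the formula is satisfiable.
\end{proof}

\subsection{Hiding an Endpoint}

Here we show how to extend ranges without making the instance easier.

\begin{lemma}\label{lm:kernel}
For every family $\mathcal F$ of sets of size at most $K$ there is a set $Z$ with $|Z|\le K^{2K+2}$ and the following property. If $\mathcal F'$ is another such family, $L\in\mathcal F$ and $L'\in\mathcal F'$, then some $\tilde L\in\mathcal F$ and $\tilde L'\in\mathcal F'$ satisfy $\tilde L\cap\tilde L'\subseteq L\cap L'\cap Z$.
\end{lemma}
\begin{proof}
Call a set $C$ of size at most $K$ a \emph{kernel} of $\mathcal F$ if for every $X$ with $|X|\le K$ some member of $\mathcal F$ meets $X$ only inside $C$. Every member of $\mathcal F$ is a kernel. The core of a sunflower of $K+1$ kernels is a kernel, since one of them meets $X$ only inside the core. By Lemma~\ref{lm:sun}, the union $Z$ of the minimal kernels has the stated size.

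Take minimal kernels $C\subseteq L$ of $\mathcal F$ and $C'\subseteq L'$ of $\mathcal F'$. Choose $\tilde L$ with $\tilde L\cap C'\subseteq C$, and then $\tilde L'$ with $\tilde L'\cap\tilde L\subseteq C'$. Then $\tilde L\cap\tilde L'\subseteq C\cap C'$.
\end{proof}

Given a list instance, let $K$ be $q$ times the larger budget and let $A=qm^TK^{2K+2}$. A \emph{lift} of the instance replaces each line by the strings of lengths $1,\dots,m$ over $\mathbb Z_A=\{0,\dots,A-1\}$, in lexicographic order. A string precedes its extensions, and the strings with a given prefix form an interval. We write $c_{\le h}$ for the prefix of $c$ of length $h$.

Each player $u$ has a copy $(u,c)$ for every tuple $c=(c^1,\dots,c^T)$ of strings of length $m$. Budgets are unchanged. A demand $(u,v,Q)$ with intervals $[a_t,b_t]$ gives a demand between $(u,c)$ and $(v,\hat c)$ whenever $c^t_{\le b_t}=\hat c^t_{\le b_t}$ for all $t$. On line $t$ its range may be any interval that contains $c^t_{\le a_t},\dots,c^t_{\le b_t}$ and consists of strings with prefix $c^t_{\le a_t}$.

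\begin{lemma}\label{lm:lift}
A lift preserves feasibility and decreases the value by at most $1$.
\end{lemma}
\begin{proof}
For feasibility, $(u,c)$ lists $c^t_{\le h}$ whenever $u$ lists point $h$ of line $t$.

Now take an optimal solution of the lift. For $b\in[m]^T$, let $\mathcal F(u,c,b)$ be the family of lists of the kept copies of $u$ that have the prefixes $c^t_{\le b_t}$. Let $Z(u,c,b)$ be its set from Lemma~\ref{lm:kernel}; it depends on $c$ only through these prefixes.

Choose one uniformly random $c$ for all players. Discard $u$ if $(u,c)$ is discarded. Also discard a left player $u$ if, for some $b$ and some $t$ with $b_t<m$, the set $Z(u,c,b)$ has a string on line $t$ with prefix $c^t_{\le b_t+1}$. This has probability at most $m^TK^{2K+2}/A=1/q$. For a kept player $u$, replace each string on line $t$ in $L(u,c)$ by the length of its longest common prefix with $c^t$, omitting zeros. The expected cost grows by at most $1$.

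Consider a demand between kept players $u,v$ with intervals $[a_t,b_t]$. Every list in $\mathcal F(u,c,b)$ shares with every list in $\mathcal F(v,c,b)$ a string that lies on some line $t$ and has prefix $c^t_{\le a_t}$. By Lemma~\ref{lm:kernel}, there is such a string in $L(u,c)\cap L(v,c)\cap Z(u,c,b)$. Since $u$ is kept, this string is replaced by a point of $[a_t,b_t]$.
\end{proof}

\subsection{Merging Lines}

To merge two intervals into one, we make the points between them too expensive. The next lemma lets a player pay $M$ for a point outside a given gap and $M^2$ for a point inside it. For an increasing map $\phi$ we write $\phi[a,b]=[\phi(a),\phi(b)]$.

\begin{lemma}\label{lm:array}
Let $M\le A$. There is a family $(\phi_\omega)_{\omega\in\Omega}$ of increasing maps $[m]\to[m']$, with $m'$ and $|\Omega|$ bounded by a constant number of exponentiations of $m+A$, that has the following property. For all $x,y\in[m]$ with $x+1<y$ there are permutations $\omega\mapsto\omega_{ij}$ of $\Omega$, for $i,j\in[M]$, such that for all but an $M/A$ fraction of $\omega$ the maps $\phi_{ij}=\phi_{\omega_{ij}}$ satisfy:
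\begin{enumerate}
\item on $[1,x]$, $\phi_{ij}$ depends only on $i$, and the intervals $\phi_{ij}[1,x]$ for different $i$ are disjoint;
\item on $[y,m]$, $\phi_{ij}$ depends only on $j$, and the intervals $\phi_{ij}[y,m]$ for different $j$ are disjoint;
\item the $M^2$ intervals $\phi_{ij}[x+1,y-1]$ are disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
For $c\in\mathbb Z_A^l$, the map $\tau_c(h)=c_{\le h}$ is increasing from $[l]$ to the line of strings. Let $e_t$ be the $t$-th unit vector. We use two ways to modify $\tau_c$.

The \emph{split at $t$} consists of the maps $\tau_{c+je_{t+1}}$, $j\in[M]$. They agree on $[1,t]$ and send $[t+1,l]$ into disjoint intervals. The \emph{escape at $t$} is $\tau_{c+e_{t+1}}$. It agrees with $\tau_c$ on $[1,t]$. Unless $c_{t+1}=A-1$, it sends $[t+1,l]$ into an interval to the right of $\tau_c(l)$, and these intervals are disjoint for different $t$. Reversing both lines gives maps $\bar\tau_c$. Their split at $t$ gives maps that agree on $[t+1,l]$ and send $[1,t]$ into disjoint intervals.

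For $\omega=(c,c',c'')$, with strings of the appropriate lengths, let $\phi_\omega=\bar\tau_{c''}\circ\tau_{c'}\circ\tau_c$. Let $o$ be the largest value of $\tau_{c'}$. To get $\omega_{ij}$, replace $\tau_c$ by the $j$-th map of its split at $x$, and let $t_j$ be the image of $y-1$ under this map. Replace $\tau_{c'}$ by its escape at $t_j$, and $\bar\tau_{c''}$ by the $i$-th map of its split at $o$. Each string is shifted by a vector that depends only on the earlier strings, so this permutes $\Omega$.

For all but an $M/A$ fraction of $\omega$, no $j$ has $c'_{t_j+1}=A-1$. Consider the images after the first two maps. The image of $[1,x]$ does not depend on $j$ and is at most $o$. The images of $[x+1,y-1]$ are at most $o$ and lie in disjoint intervals for different $j$. The $t_j$ are distinct, so the images of $[y,m]$ lie in disjoint intervals to the right of $o$. The third map separates the points up to $o$ according to $i$, and does not depend on $i$ beyond $o$. This gives all three claims.
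\end{proof}

\begin{lemma}\label{lm:merge}
An instance with an even number $T$ of lines and left budget $\kappa\ge T$ can be transformed into one with $T/2$ lines, left budget $q^2\kappa^2$ and the same right budget. The transformation preserves feasibility and decreases the value by at most $4$.
\end{lemma}
\begin{proof}
First take the lift with intervals $[c^t_{\le a_t},c^t]$, where $c$ belongs to the left player. Now the right end of each interval depends only on the left player. Pair up the lines. In each pair, concatenate the first line, a new middle point, and the reverse of the second line. On a concatenated line $[m]$, every range of a left player $u$ has the form $[a,x]\cup[y,b]$. Here $x$ and $y$ depend only on $u$ and the line, and the middle point is strictly between them.

Apply Lemma~\ref{lm:array} on each line with $M=q^2\kappa$ and $A=qTM$. Every player gets a copy for each $\omega\in\Omega^{T/2}$. For a left copy $(u,\omega)$, define $\omega_{ij}$ and $\phi_{ij}$ line by line from the points $x,y$ of $u$. Call the copy \emph{regular} if the three properties hold on all lines. At most a $1/q$ fraction of the copies of $u$ are not regular. For each demand $(u,v,Q)$, each regular $(u,\omega)$ and all $i,j$, create a demand between $(u,\omega)$ and $(v,\omega_{ij})$ with the interval $\phi_{ij}[a,b]$ on each line. The new left budget is $M\kappa$.

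For feasibility, $(v,\omega)$ lists the image of $L(v)$ under $\phi_\omega$. A regular copy $(u,\omega)$ lists all images $\phi_{ij}(p)$ of the points $p\in L(u)$ outside $[x+1,y-1]$. Each such point has $M$ images.

Now take an optimal solution of the new instance. Choose a uniform $\omega^*$ and let $\phi=\phi_{\omega^*}$. \emph{Round} a point of $\phi[1,m]$ by moving away from the image of the middle point until a point $\phi(p)$ is reached, and return $p$. A right player $v$ uses the rounded list of $(v,\omega^*)$, ignoring points outside $\phi[1,m]$, and is discarded if that copy is.

A left player $u$ chooses uniform $i,j$ and the $\omega$ with $\omega_{ij}=\omega^*$. The triple $(\omega,i,j)$ is uniform. Discard $u$ if $(u,\omega)$ is discarded, is not regular, or lists a point of some $\phi[x+1,y-1]$. For a regular kept copy, the last event has probability at most $qM\kappa/M^2=1/q$ by property 3. A kept $u$ lists $x$ and $y$ on each line, and the rounded points of $L(u,\omega)$ that lie in $\phi[1,x]\cup\phi[y,m]$.

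The $2M$ intervals in properties 1 and 2 are pairwise disjoint, since an interval of the first kind and one of the second come from a common increasing map. So each point of $L(u,\omega)$ is used with probability at most $1/M$, which matches the ratio of the budgets. The two new reasons for discarding and the points $x,y$ each add at most $1$ to the expected cost. The lift adds another $1$.

Finally, consider a demand between kept players. Their copies share a point of some $\phi[a,b]$, and it rounds to some $p\in[a,b]$. Only points of $\phi[x+1,y-1]$ round into $[x+1,y-1]$. So $p\in[a,x]\cup[y,b]$, and both players list $p$.
\end{proof}

\subsection{From a Line to a Graph}

Call an instance with one line \emph{anchored} if every player has a fixed point, its \emph{anchor}, and the range of each demand is the interval between the two anchors.

Two lifts make any one-line instance anchored. In the first we use the intervals $[c_{\le a},\hat c]$, whose right end depends only on the right player. We reverse the line, so that the left end $a$ depends only on the right player. In the second lift we use $[\hat c_{\le a},c]$. Replicating all players of a side equally changes neither feasibility nor the value, so we can also make the two sides equally large.

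Take an anchored instance with a line $[m]$, with $N$ players on each side, and with both budgets equal to $\kappa$. Let $p$ be a prime between $10(N+m)^3$ and twice that number. We construct a graph from the affine plane $\mathbb F_p^2$, which has $p^2+p$ lines, $p+1$ through each point.
\begin{enumerate}
\item For each affine line $\ell$, add a path $H_\ell$ on a copy of $[m]$ with edges of length $1$.
\item For each player $u$ and $\xi\in\mathbb F_p^2$, add a \emph{terminal} $(u,\xi)$. For each $\ell\ni\xi$, join it to the anchor of $u$ in $H_\ell$ by a \emph{long} edge of length $8m$.
\item For each two players, possibly equal, with no demand between them, add a \emph{special} vertex joined to all their terminals by edges of length $7m$.
\item Add one more special vertex $z$, joined to all terminals by edges of length $9m$ and to all path vertices by edges of length $7m$.
\end{enumerate}
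To make shortest paths unique, add $2^{-i}$ to the length of the $i$-th edge. Every new shortest path is also shortest under the original lengths, which we use below. All vertices are within $16m$ of $z$, so $D\le32m+1$. Let $n_1=2Np^2$ be the number of terminals and let $\lambda=\kappa(p+1)$.

\begin{lemma}\label{lm:graph}
If the instance is feasible, the graph has an \hl\ of maximum size at most $4\lambda$ and total size at most $4\lambda n_1$. If the instance has value $\gamma$, then in every \hl\ the labels of the terminals have average size at least $\gamma\lambda/2$.
\end{lemma}
\begin{proof}
Suppose the instance is feasible. Every label gets its own vertex and all special vertices. A vertex of $H_\ell$ gets all of $H_\ell$. A terminal $(u,\xi)$ gets the anchor and the list of $u$ in each $H_\ell$ with $\ell\ni\xi$. There are at most $4N^2$ special vertices. By the choice of $p$, each label has size at most $3\lambda$, and the labels of non-terminals have total size at most $p^3\le\lambda n_1$.

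It remains to cover shortest paths that avoid special vertices. Two path vertices are within distance $14m$, so such a path between them stays in one $H_\ell$. A terminal and a path vertex are within $16m$, so the path has one long edge and passes through the anchor. Two terminals are within $18m$, so the path has two long edges and joins the two anchors in some $H_\ell$. Its length exceeds $14m$, so the players have a demand, and their lists share a point on this path.

Conversely, let $u,v$ have a demand, and let $\xi\ne\xi'$ lie on the affine line $\ell$. The path from $(u,\xi)$ to $(v,\xi')$ through $H_\ell$ is shorter than $17m$. Any other path passes through $z$ or through a third terminal, and has length at least $18m$.

Fix an \hl. Among the hubs of the terminals over points of $\ell$, let $c_\ell$ count those in $H_\ell$, and let $c'_\ell$ count those that are terminals over another point of $\ell$. No entry of a label is counted for two lines. Choose distinct random points $\xi_u\in\ell$ for the players, and give $u$ the list $L(u,\xi_u)\cap H_\ell$. If a demand is unmet, one of its two chosen terminals is a hub of the other. In that case add a point of the range to both lists. We obtain a solution without discards, so
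\[
\gamma\kappa N\le\frac{c_\ell}{p}+\frac{2c'_\ell}{p(p-1)}\le\frac{c_\ell+c'_\ell}{p}.
\]
Summing over $\ell$, the terminals have at least $\gamma\kappa Np(p^2+p)=\gamma\lambda n_1/2$ hubs.
\end{proof}

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that, on undirected graphs with unique shortest paths, it is NP-hard to approximate the total size or the maximum size of an \hl\ within $2^{c\log^*n}$. For every large constant $D_0$, the same holds for the factor $2^{c\log^*D_0}$ on graphs with $D\le D_0$.
\end{theorem}
\begin{proof}
The instance of Lemma~\ref{lm:base} has $2^{k+3}$ lines. Apply Lemma~\ref{lm:merge} $k+3$ times, exchanging the two sides after each application. Since $k+3$ is even, the final budgets are equal. Then make the instance anchored. A satisfiable formula gives a feasible instance. An unsatisfiable one gives value at least $q/160-4(k+3)-2\ge q/200$ for large $k$. By Lemma~\ref{lm:graph}, both objectives have a gap of $2^k/1600$.

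Consider the length of the lines, the budgets, and the factor by which the instance is larger than the Label Cover instance. Initially these are bounded by a constant number of exponentiations of $q$. Each of the $O(k)$ transformations adds a constant number of exponentiations. So they stay below $\tow(C'k)$ for a constant $C'$, and the reduction takes time polynomial in $n_0$ and $\tow(C'k)$.

For the first claim, take the largest odd $k$ with $\tow(C'k)\le n_0$. The reduction is then polynomial and $k=\Omega(\log^*n)$. For the second, take the largest odd $k$ with $32\tow(C'k)+1\le D_0$.
\end{proof}

\section{Concluding Remarks}

Together with~\cite{CHKZ,BGGN,AMO}, our results show that, unless $\mathrm P=\mathrm{NP}$, uniqueness of shortest paths lowers the best approximation ratio for \hl\ from $\Theta(\log n)$ to $2^{\Theta(\log^*n)}$. We have not optimized the constants in the exponent, and those in the two theorems do not match. Our hard instances are weighted and have vertices of large degree. It remains open whether a constant ratio is possible on restricted classes, such as planar graphs with unique shortest paths.

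\end{document}
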